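\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{cyr}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{cyr}{"58}
\DeclareMathSymbol{\Be}{\mathord}{cyr}{"42}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Un}{Un}
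\DeclareMathOperator{\ob}{ob}
\newcommand{\bA}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\ol}{\overline}
\newcommand{\kx}{\ol k^\times}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\ab}{\mathrm{ab}}

\begin{document}
\title[The elementary obstruction]{The elementary obstruction without finiteness of Tate--Shafarevich groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth variety with an adelic point over a number field has no elementary obstruction exactly when its locally constant algebraic Brauer classes give no Brauer--Manin obstruction. This answers a question of Borovoi, Colliot-Th\'el\`ene and Skorobogatov. We also prove, over every field of characteristic zero, that the elementary obstruction vanishes exactly when an abelian birational section exists. Both statements were known over number fields assuming the finiteness of Tate--Shafarevich groups. We then answer a question of Wouters on Weil restrictions and a question of Wittenberg on open subsets.
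\end{abstract}
\maketitle

\section{Introduction}\label{sec_intro}
Let $X$ be a smooth geometrically integral variety over a field $k$ of characteristic zero. The elementary obstruction $\ob(X)$ of Colliot-Th\'el\`ene and Sansuc \cite{CS} is the class of the extension of Galois modules
\[
1\to\kx\to\ol k(X)^\times\to\ol k(X)^\times/\kx\to1.
\]
It vanishes if $X$ has a zero-cycle of degree one. When $k$ is a number field, a second obstruction is given by the set $X(\bA_k)^\Be$ of adelic points orthogonal to the locally constant algebraic Brauer classes.

Borovoi, Colliot-Th\'el\`ene and Skorobogatov \cite[Thm.~2.13]{BCS} proved that if $X(\bA_k)\neq\emptyset$ and $\ob(X)=0$, then $X(\bA_k)^\Be\ne\emptyset$, and they asked whether the converse holds. For proper $X$ with free geometric Picard group it does, by \cite[Prop.~3.3.2]{CS}. Wittenberg \cite[Thm.~3.3.1]{Wi}, using work of Eriksson and Scharaschkin \cite{ES}, proved the converse when the Tate--Shafarevich group of the Picard variety is finite. Under the same hypothesis, Esnault and Wittenberg \cite{EW} proved that $\ob(X)=0$ if and only if $X$ has an \emph{abelian birational section}, that is, a continuous splitting of
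\[
1\to\Gal(\ol k(X)^\ab/\ol k(X))\to\Gal(\ol k(X)^\ab/k(X))\to\Gal(\ol k/k)\to1.
\]

We remove the finiteness hypothesis from both results. In Theorem \ref{thm_main} we show that
\[
X(\bA_k)^\Be\neq\emptyset\quad\Longrightarrow\quad\ob(X)=0
\]
for every $X$ over a number field. The same theorem shows that $\ob(X)=0$ exactly when the Albanese torsor of a small open subset of $X$ lies in the maximal divisible subgroup of its Tate--Shafarevich group. In Theorem \ref{thm_section} we prove the equivalence of Esnault and Wittenberg over every field of characteristic zero. Some other conditional results of \cite{Wi,EW} do need a hypothesis: they are equivalent to the vanishing of these divisible subgroups (Corollary \ref{cor_sha} and Remark \ref{rk_EW}).

Brauer--Manin sets commute with products, by Skorobogatov and Zarhin \cite{SZ} and, for open varieties, Lv \cite{Lv}. For Weil restrictions see \cite{Zh}. Wouters \cite[Question~3]{Wo} asked whether the vanishing of $\ob$ is invariant under Weil restriction, and obtained positive answers for products and Weil restrictions under conditions on the Picard group. In Theorem \ref{thm_product} we prove both compatibilities for all varieties over number fields, $p$-adic fields and real closed fields. In Theorem \ref{thm_counter} we show that both fail over general fields.

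Finally, Wittenberg \cite[Rem.~2.6]{Wi} asked whether $\ob(X)$ must vanish if $\kx\to\ol k[U]^\times$ has an equivariant retraction for every dense open $U\subset X$. Theorem \ref{thm_open} gives a counterexample. Its base field is infinitely generated, and we do not decide this last question over number fields.

The conditional proofs produce a rational point on an Albanese torsor. We use instead the limit of a tower of $n$-coverings of that torsor, as Creutz \cite{Cr} used $n$-coverings to obtain unconditional results on the Brauer--Manin sets of torsors under abelian varieties. In the limit, the Picard group and the units modulo constants become $\QQ$-vector spaces, hence injective Galois modules. The only obstruction that then remains lies in the Brauer groups of finite extensions of $k$ (Proposition \ref{prop_key}), where the Hasse principle applies. The tower is supplied by the duality theorems of Harari and Szamuely \cite{HSz05,HSz08}.

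\smallskip
\noindent\textbf{Notations.}
All fields have characteristic zero, and all varieties are smooth and geometrically integral. We write $\Gamma=\Gamma_k=\Gal(\ol k/k)$ and $\ol X=X\times_k\ol k$. Galois modules are discrete, and $\mathbf D(k)$ is their bounded below derived category. The maximal divisible subgroup of an abelian group $B$ is $B_\dv$.

For a non-empty quasi-compact separated $k$-scheme $Y$ with structure morphism $p$, put $\cK(Y)=\tau_{\le1}\mathbf Rp_*\Gm$. It fits into a distinguished triangle
\[
\kx\to\cK(Y)\to\cN(Y)\xrightarrow{e(Y)}\kx[1].
\]
The cohomology of $\cN(Y)$ is $\Un(\ol Y)=\ol k[Y]^\times/\kx$ in degree $0$ and $\Pic\ol Y$ in degree $1$. Up to a shift, these are the complexes of Harari and Skorobogatov \cite{HSk}.

The Albanese torsor $U\to\Alb^1_U$ of a variety $U$ is the universal morphism to a torsor under a semi-abelian variety, which is denoted by $\Alb^0_U$ (see \cite[\S2 and Appendix]{Wi}).

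If $k$ is a number field and $G$ a semi-abelian variety, $\Sha(G)$ is the kernel of $H^1(k,G)\to\prod_vH^1(k_v,G)$. The group $\Be(X)$ consists of the classes in $\ker(\Br X\to\Br\ol X)$ that are constant over every $k_v$. The set $X(\bA_k)^\Be$ is either empty or all of $X(\bA_k)$.

\section{A vanishing criterion and abelian birational sections}\label{sec_key}
An \emph{augmented complex} is an object $\cK$ of $\mathbf D(k)$ with cohomology in degrees $0$ and $1$, together with a morphism $\kx\to\cK$ that is injective on $H^0$. Morphisms of augmented complexes are required to commute with the morphisms from $\kx$. We say that $\cK$ \emph{splits} if $\kx\to\cK$ has a retraction. The first lemma is standard (cf.\ \cite[Prop.~2.2.4]{CS}).

\begin{lemma}\label{lem_split}
For a variety $X$, the following are equivalent: $\ob(X)=0$; $\cK(X)$ splits; $e(X)=0$.
\end{lemma}
\begin{proof}
The last two conditions are equivalent for any distinguished triangle. Since $X$ is smooth, $\cK(X)$ is represented by $[\ol k(X)^\times\to\Div\ol X]$. This gives a distinguished triangle
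\[
\Div\ol X[-1]\to\cK(X)\to\ol k(X)^\times\to\Div\ol X.
\]
As $\Div\ol X$ is a permutation module, $\Ext^1_\Gamma(\Div\ol X,\kx)=0$ by Shapiro's lemma and Hilbert's Theorem 90. Hence every morphism $\cK(X)\to\kx$ factors through $\ol k(X)^\times$.
\end{proof}

In particular, if $Y\to X$ is a morphism of varieties and $\ob(Y)=0$, then $\ob(X)=0$. The vanishing of $\ob(X)$ depends only on $k(X)$, persists over finite extensions of $k$, and makes $\Br k\to\Br X$ injective.

\begin{lemma}\label{lem_inj}
Let $V$ be a uniquely divisible $\Gamma$-module. Then $V$ is injective, and it is a direct summand of a direct sum of modules $\QQ[\Gamma/\Gamma_L]$ with $L/k$ finite.
\end{lemma}
\begin{proof}
Each vector generates a finite-dimensional rational representation of a finite quotient of $\Gamma$. By Maschke's theorem, uniquely divisible $\Gamma$-modules therefore form a semisimple category. So $\Hom_\Gamma(-,V)=\Hom_\Gamma(-\otimes\QQ,V)$ is exact, and a surjection onto $V$ from a sum of modules $\QQ[\Gamma/\Gamma_L]$ splits.
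\end{proof}

\begin{proposition}\label{prop_key}
Let $X$ be a variety and $\cK(X)\to\cK$ a morphism of augmented complexes. Assume that
\begin{enumerate}[\upshape (a)]
\item $V_0=H^0(\cK)/\kx$ and $V_1=H^1(\cK)$ are uniquely divisible;
\item $\Br L\to\HH^2(L,\cK)$ is injective for every finite extension $L/k$.
\end{enumerate}
Then $\ob(X)=0$. If $V_1=0$, then {\upshape(b)} follows from {\upshape(a)}.
\end{proposition}
\begin{proof}
Complete the augmentation to a distinguished triangle $\kx\to\cK\to\cN\xrightarrow{e}\kx[1]$. By Lemma \ref{lem_inj} we have $\Ext^2_\Gamma(V_1,V_0)=0$, so $\cN\cong V_0\oplus V_1[-1]$. Thus $\HH^1(L,\cN)=V_1^{\Gamma_L}$, and (b) says that the maps
\begin{equation}\label{eq_boundary}
e_*\colon V_1^{\Gamma_L}\to\Br L
\end{equation}
are zero. This proves the last assertion.

Let $e_1\in\Ext^2_\Gamma(V_1,\kx)$ be the restriction of $e$ to $V_1[-1]$. We claim that $e_1=0$. By Lemma \ref{lem_inj} it is enough to see that $f^*e_1=0$ for every $f\colon\QQ[\Gamma/\Gamma_L]\to V_1$. By Shapiro's lemma, $f$ corresponds to a $\Gamma_L$-map $f'\colon\QQ\to V_1$, and $f^*e_1$ to $f'^*e_1\in\Ext^2_{\Gamma_L}(\QQ,\kx)$. Choose a resolution $0\to F_1\to F_0\to\QQ\to0$ by free abelian groups with trivial action. By Hilbert's Theorem 90, $\Ext^1_{\Gamma_L}(F_1,\kx)=0$. So we have an injection
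\[
\Ext^2_{\Gamma_L}(\QQ,\kx)\hookrightarrow\Ext^2_{\Gamma_L}(F_0,\kx)=\prod\Br L,
\]
where the product runs over a basis of $F_0$. Each component of the image of $f'^*e_1$ is a value of \eqref{eq_boundary}. The claim follows.

Let $X^c$ be a smooth compactification of $X$. The composite $\cK(X^c)\to\cK(X)\to\cK$ extends to a morphism of triangles. Hence $e(X^c)=e\circ\theta$ for a morphism
\[
\theta\colon\cN(X^c)=(\Pic\ol{X^c})[-1]\to V_0\oplus V_1[-1].
\]
The first component of $\theta$ lies in $\Ext^1_\Gamma(\Pic\ol{X^c},V_0)$, which is zero because $V_0$ is injective. So $e(X^c)$ factors through $e_1=0$, and Lemma \ref{lem_split} applies.
\end{proof}

\begin{theorem}\label{thm_section}
A variety $X$ over a field of characteristic zero has an abelian birational section if and only if $\ob(X)=0$.
\end{theorem}
\begin{proof}
We use the Kummer-theoretic description of sections from \cite{EW}. The group $N=\ol k(X)^\times/\kx$ is free, being a subgroup of $\Div\ol{X^c}$. Let $R$ be the group of elements of $\ol k(X)^\ab$ that have a positive power in $\ol k(X)^\times$. Then $R$ is divisible and $R/\kx=N\otimes\QQ$.

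A section makes $R$ a discrete $\Gamma$-module containing $\ol k(X)^\times$ as a submodule. Proposition \ref{prop_key}, applied to $\cK(X)\to\ol k(X)^\times\to R$, gives $\ob(X)=0$.

The converse is contained in \cite{EW}, and we recall the argument. If $\ob(X)=0$, lift $N$ to a submodule of $\ol k(X)^\times$ and extend the inclusion to a homomorphism $N\otimes\QQ\to R$. Kummer theory identifies $\ol k(X)^\ab$ with $\ol k(X)\otimes_{\ol k[N]}\ol k[N\otimes\QQ]$. The diagonal action of $\Gamma$ on this field is a section.
\end{proof}

The criterion also answers Question (2) of \cite[\S2.1]{BCS}.

\begin{proposition}\label{prop_place}
Let $X$ be a $k$-variety and $K/k$ an extension that admits a $k$-place to $k$. If $\ob(X_K)=0$, then $\ob(X)=0$.
\end{proposition}
\begin{proof}
Let $\mathcal O\subset K$ be the valuation ring of the place, with maximal ideal $\mathfrak m$ and value group $\Lambda$. The field $k$ is algebraically closed in $K$. The ring $\mathcal O\otimes_k\ol k$ is a valuation ring of $K\ol k$ with value group $\Lambda$ and residue field $\ol k$.

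The group $M=K^\times/(1+\mathfrak m)$ is an extension of $\Lambda$ by $k^\times$. The quotient of $(K\ol k)^\times$ by its principal units is the amalgamated sum $\kx\oplus_{k^\times}M$, with $\Gamma$ acting trivially on $M$. Since $\Ext^1_\ZZ(\Lambda\otimes\QQ,k^\times)\to\Ext^1_\ZZ(\Lambda,k^\times)$ is onto, $M$ embeds in an extension $M'$ of $\Lambda\otimes\QQ$ by $k^\times$.

A $\Gamma_K$-equivariant retraction $\ol K(X)^\times\to\ol K^\times$ sends $\ol k(X)^\times$ into $(K\ol k)^\times$. We obtain a $\Gamma$-map $\ol k(X)^\times\to\kx\oplus_{k^\times}M'$ that is the identity on $\kx$. The quotient of its target by $\kx$ is $\Lambda\otimes\QQ$, so Proposition \ref{prop_key} applies.
\end{proof}

\section{The elementary obstruction over a number field}\label{sec_nf}
Call a variety $U$ \emph{small} if it has a smooth compactification $U^c$ such that the divisors supported outside $\ol U$ generate $\NS\ol{U^c}$. Since N\'eron--Severi groups are finitely generated, every variety has a small dense affine open subset.

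\begin{theorem}\label{thm_main}
Let $X$ be a variety over a number field $k$, and let $U\subset X$ be a small dense open subset. The following are equivalent:
\begin{enumerate}[\upshape (i)]
\item $\ob(X)=0$;
\item the class of $\Alb^1_U$ lies in $\Sha(\Alb^0_U)_\dv$.
\end{enumerate}
If $X(\bA_k)\neq\emptyset$, they are also equivalent to
\begin{enumerate}[\upshape (i)]
\setcounter{enumi}{2}
\item $X(\bA_k)^\Be\neq\emptyset$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $Z=\Alb^1_U$. By Lemma \ref{lem_alb} below, (i) is equivalent to $\ob(Z)=0$. By Proposition \ref{prop_torsor} below, this is equivalent to (ii), and also to $Z(\bA_k)^\Be\ne\emptyset$.

If $X(\bA_k)\ne\emptyset$, then (i) implies (iii) by \cite[Thm.~2.13]{BCS}. Assume (iii). Then $U(\bA_k)\neq\emptyset$ by the implicit function theorem and the Lang--Weil estimates. Moreover $\Be(U)=\Be(X)$ by \cite[Lem.~6.1]{Sa}. Hence $U(\bA_k)^\Be\ne\emptyset$, and so $Z(\bA_k)^\Be\ne\emptyset$ by functoriality.
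\end{proof}

We state the comparison with Albanese torsors in the generality needed in Section \ref{sec_product}. The computation of the Picard group of a product of open varieties from their compactifications follows \cite[\S2]{Lv}.

\begin{lemma}\label{lem_alb}
Let $k$ be any field of characteristic zero, and let $U\to Z$ be one of the following:
\begin{enumerate}[\upshape (a)]
\item a finite product of morphisms $U_j\to\Alb^1_{U_j}$, with each $U_j$ small;
\item the Weil restriction of $U'\to\Alb^1_{U'}$, with $U'$ small and affine over a finite extension of $k$.
\end{enumerate}
Then $\ob(U)=0$ if and only if $\ob(Z)=0$.
\end{lemma}
\begin{proof}
The morphism $U\to Z$ gives one implication. For the other, by Lemma \ref{lem_split}, it suffices to construct a morphism of augmented complexes $\cK(U)\to\cK(Z)$.

In both cases $\ol U\to\ol Z$ is a product of Albanese morphisms $V_j\to G_j$ of small $\ol k$-varieties, and $\Gamma$ permutes the factors. Let $Y_j$ be a compactification of $V_j$ as in the definition of smallness, and let $A_j$ be its Albanese variety. Let $D_j$ be the group of divisors supported on $Y_j\setminus V_j$, and put $D_j^0=\ker(D_j\to\NS Y_j)$. By Serre's description \cite{Se} (see also \cite[Appendix]{Wi}), $G_j$ is the extension of $A_j$ by the torus with character group $D^0_j$ defined by the class map $D_j^0\to\Pic^0Y_j=\Pic^0A_j$.

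Write $Y$, $A$, $D$, $D^0$ for the products over $j$. We have exact sequences
\begin{gather*}
0\to\Un(\ol Z)\to D^0\to\Pic A\to\Pic\ol Z\to0,\\
0\to\Un(\ol U)\to D\to\Pic Y\to\Pic\ol U\to0,
\end{gather*}
and pull-back, with the inclusion $D^0\subset D$, maps the first to the second. Principal divisors in $D$ lie in $D^0$, and $\Pic^0A=\Pic^0Y$. So $\Un(\ol Z)\to\Un(\ol U)$ is bijective.

Let $\Pic'A\subset\Pic A$ and $\Pic'Y\subset\Pic Y$ consist of the classes whose restriction to each factor is algebraically trivial. This condition does not depend on base points. By the theorem of the cube and the description of divisorial correspondences (cf.\ \cite[Prop.~1.7]{SZ}), both groups are
\[
\bigoplus_j\Pic^0A_j\oplus\bigoplus_{i<j}\Hom(A_i,A_j^\vee),
\]
and pull-back identifies them. By smallness, $\Pic Y/\Pic'Y=\bigoplus_j\NS Y_j=D/D^0$. Hence $\Pic\ol U$ is the quotient of $\Pic'Y$ by the image of $D^0$. It follows that the image $P$ of $\Pic'A$ in $\Pic\ol Z$, which is a $\Gamma$-submodule, maps isomorphically onto $\Pic\ol U$.

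Define $\cK_P$ by a distinguished triangle $\cK_P\to\cK(Z)\to(\Pic\ol Z/P)[-1]\to$. It is an augmented complex with $H^0=\ol k[Z]^\times$ and $H^1=P$. We have shown that the composite $\cK_P\to\cK(Z)\to\cK(U)$ is an isomorphism. Its inverse, followed by $\cK_P\to\cK(Z)$, is the required morphism.
\end{proof}

\begin{proposition}\label{prop_torsor}
Let $Z$ be a torsor under a semi-abelian variety $G$ over a number field $k$. The following are equivalent:
\begin{enumerate}[\upshape (i)]
\item $\ob(Z)=0$;
\item $Z(\bA_k)^\Be\ne\emptyset$;
\item $[Z]\in\Sha(G)_\dv$.
\end{enumerate}
\end{proposition}
\begin{proof}
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are known, and we recall their sources.

(i)$\Rightarrow$(ii). We have $\ob(Z_{k_v})=0$ for every place $v$ by \cite[Prop.~2.12]{BCS}. Over a $p$-adic or real closed field, a torsor under a semi-abelian variety with $\ob=0$ has a rational point \cite[Thm.~3.2]{BCS}. So $Z(\bA_k)\ne\emptyset$, and (ii) follows from \cite[Thm.~2.13]{BCS}.

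(ii)$\Rightarrow$(iii). Let $M$ be the $1$-motive dual to $G$. Harari and Szamuely construct a pairing $\Sha(G)\times\Sha^1(M)\to\QQ/\ZZ$ whose left kernel is $\Sha(G)_\dv$ \cite[Thm.~0.2]{HSz05}. They also construct a map $\iota\colon\Sha^1(M)\to\Be(Z)/\Br k$ such that the pairing of $[Z]$ with $\alpha$ equals, up to sign, the Brauer--Manin pairing of an adelic point of $Z$ with $\iota(\alpha)$ \cite[proof of Thm.~1.1]{HSz08}. Neither statement uses a finiteness hypothesis. Together they give (iii).

(iii)$\Rightarrow$(i). Choose torsors $Z_1=Z,Z_2,Z_3,\dots$ with classes in $\Sha(G)_\dv$ and $(n+1)[Z_{n+1}]=[Z_n]$. Identifying $Z_n$ with $Z_{n+1}/G[n+1]$ gives a tower of finite \'etale morphisms. Let $Z_\infty$ be its limit. We check the hypotheses of Proposition \ref{prop_key} for $\cK(Z)\to\cK(Z_\infty)$.

After a choice of compatible base points over $\ol k$, the transition maps become multiplication by $2,3,\dots$ on $\ol G$. Let $A$ be the maximal abelian quotient of $\ol G$. Then $\Un(\ol G)=\Hom(\ol G,\Gm)$, and $\Pic\ol G$ is an extension of $\NS A$ by a quotient of $\Pic^0A$. Pull-back by multiplication by $m$ acts as $m$ on $\Hom(\ol G,\Gm)$ and on $\Pic^0A$, and as $m^2$ on $\NS A$. Therefore
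\[
\Un(\ol Z_\infty)=\varinjlim\Un(\ol Z_n)\qquad\text{and}\qquad\Pic\ol Z_\infty=\varinjlim\Pic\ol Z_n
\]
are uniquely divisible. This is (a).

Let $L/k$ be finite, and suppose that $\beta\in\Br L$ dies in $\HH^2(L,\cK(Z_\infty))$. Then it dies in $\Br Z_{\infty,L}=\varinjlim\Br Z_{n,L}$, hence on some $Z_{n,L}$. This variety has points over all completions of $L$. So $\beta$ is everywhere locally trivial, and $\beta=0$ by the Albert--Brauer--Hasse--Noether theorem. This is (b).
\end{proof}

Wittenberg \cite[\S3.3]{Wi} derived statement (ii) of the next corollary from the finiteness of Tate--Shafarevich groups. Statement (iii) is Question (1) of \cite[\S2.1]{BCS}, which has a negative answer over general fields \cite{EW}.

\begin{corollary}\label{cor_sha}
For a number field $k$, the following are equivalent:
\begin{enumerate}[\upshape (i)]
\item $\Sha(A)_\dv=0$ for every abelian variety $A$ over $k$;
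\item for every $k$-variety $X$ with $\ob(X)=0$ and every dense open $U\subset X$, we have $\Alb^1_U(k)\ne\emptyset$;
\item for every $k$-variety $X$ with $\ob(X)=0$ and every extension $K/k$, we have $\ob(X_K)=0$.
\end{enumerate}
\end{corollary}
\begin{proof}
Assume (i), and write $G=\Alb^0_U$ as an extension of an abelian variety $A$ by a torus $T$. The group $\Sha(G)_\dv$ maps to zero in $\Sha(A)$. So it lies in the image of $H^1(k,T)$, which has finite exponent, and hence it is zero. Since $\ob(\Alb^1_U)=0$, Proposition \ref{prop_torsor} gives (ii).

Assume (ii), and take $U$ small. Then $U_K$ is small, and its Albanese torsor is $(\Alb^1_U)_K$ by \cite[Appendix]{Wi}. This torsor has a rational point, so Lemma \ref{lem_alb} gives (iii).

Assume (iii), and let $Z$ be a torsor with class in $\Sha(A)_\dv$. Put $B=\Pic^0_{Z/k}=A^\vee$ and $K=k(B)$. By Proposition \ref{prop_torsor} and (iii), the map $\Br K\to\Br Z_K$ is injective. So the generic point of $B$ is the class of a line bundle on $Z_K$. Extend it to a line bundle $\mathcal L$ on $Z\times B$. By the seesaw principle, over $\ol k$ this is the Poincar\'e bundle twisted by a line bundle from $B$. Thus $z\mapsto\mathcal L|_{z\times B}$ identifies the $A$-torsor $Z$ with a component $\Pic^\lambda_{B/k}$ of the Picard scheme of $B$.

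For $\mathcal M\in\Pic^\lambda_{B/k}(\ol k)$, the class $\mathcal M\otimes[-1]^*\mathcal M$ does not depend on $\mathcal M$. It is therefore a $k$-point of $\Pic^{2\lambda}_{B/k}$, and $2[Z]=0$. A divisible group killed by $2$ is zero.
\end{proof}

\begin{remark}\label{rk_EW}
By Theorem \ref{thm_section} and Proposition \ref{prop_torsor}, a torsor under an elliptic curve $E$ over a number field has an abelian birational section exactly when its class lies in $\Sha(E)_\dv$. It is shown in \cite{EW}, assuming finiteness of $\Sha$, that a curve with such a section has a divisor of degree one. For torsors under $E$, that conclusion is thus equivalent to $\Sha(E)_\dv=0$.
\end{remark}

\section{Products and Weil restrictions}\label{sec_product}
\begin{theorem}\label{thm_product}
Let $k$ be a number field, a $p$-adic field or a real closed field. Let $X$ and $Y$ be $k$-varieties, and let $X'$ be a quasi-projective variety over a finite extension $k'$ of $k$.
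\begin{enumerate}[\upshape (i)]
\item $\ob(X\times Y)=0$ if and only if $\ob(X)=0$ and $\ob(Y)=0$.
\item $\ob(R_{k'/k}X')=0$ if and only if $\ob(X')=0$.
\item If $k$ is a number field, then
\[
(X\times Y)(\bA_k)^\Be=X(\bA_k)^\Be\times Y(\bA_k)^\Be\quad\text{and}\quad(R_{k'/k}X')(\bA_k)^\Be=X'(\bA_{k'})^\Be.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
For (i) and (ii) we may replace the varieties by small dense affine open subsets and then, by Lemma \ref{lem_alb}, by the Albanese torsors of these. Let $Z$ be a torsor under a semi-abelian variety $G$. Over a number field, $\ob(Z)=0$ means that $[Z]\in\Sha(G)_\dv$, by Proposition \ref{prop_torsor}. Over the other fields and their finite extensions it means that $[Z]=0$, by \cite[Thm.~3.2]{BCS}. Both conditions are compatible with products. They are also compatible with Shapiro's isomorphism $H^1(k,R_{k'/k}G')\cong H^1(k',G')$, which sends $[R_{k'/k}Z']$ to $[Z']$ and identifies the Tate--Shafarevich groups.

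In (iii) we may assume that adelic points exist. Each set is then empty or the full set of adelic points, and Theorem \ref{thm_main} reduces the assertion to (i) and (ii).
\end{proof}

\begin{theorem}\label{thm_counter}
Let $k'=\CC((s))((t))$ and $k=\RR((s))((t))$.
\begin{enumerate}[\upshape (i)]
\item There are curves $X_1,X_2$ of genus one over $k'$ with $\ob(X_1)=0$, $\ob(X_2)=0$ and $\ob(X_1\times X_2)\ne0$.
\item There is a projective surface $X'$ over $k'$ with $\ob(X')=0$ and $\ob(R_{k'/k}X')\ne0$.
\end{enumerate}
\end{theorem}

Let $E$ be a complex elliptic curve, $a\in E[2]$ and $u\in\{s,t\}$. Denote by $E_{u,a}$ the $k'$-torsor under $E$ defined by the homomorphism $\Gal(k'(\sqrt u)/k')\to E[2]$ that sends the generator to $a$.

\begin{lemma}\label{lem_one}
We have $\ob(E_{u,a})=0$.
\end{lemma}
\begin{proof}
Let $\Omega=\bigcup_n\CC((s^{1/n}))((t^{1/n}))$ be the algebraic closure of $k'$. It has a valuation with value group $\QQ^2$ and residue field $\CC$. The geometric function field of $E_{u,a}$ is $\Omega(E)$, and $\Gamma_{k'}$ acts on its subfield $\CC(E)$ by translations. The Gauss extension of the valuation to $\Omega(E)$ is $\Gamma_{k'}$-invariant, with the same value group and with residue field $\CC(E)$. Hence we have decompositions of Galois modules
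\[
\Omega^\times=M_0\times W_0,\qquad\Omega(E)^\times=M\times W.
\]
Here $W_0$ and $W$ are the groups of principal units, $M_0=\CC^\times s^\QQ t^\QQ$, and $M=M_0\oplus_{\CC^\times}\CC(E)^\times$. The module $W_0$ is uniquely divisible, so there is an equivariant retraction $W\to W_0$ by Lemma \ref{lem_inj}.

The torsor $E_{u,a}$ is defined over the subfield $F=\CC((u))$ of $k'$. Over a field of dimension at most one, the elementary obstruction always vanishes \cite[Thm.~3.4.1]{Wi}. Restricting a retraction $\ol F(E)^\times\to\ol F^\times$, we obtain a $\Gamma_{k'}$-map $\CC(E)^\times\to\ol F^\times\subset\Omega^\times$ that is the identity on $\CC^\times$. It extends to a map $M\to\Omega^\times$ that is the identity on $M_0$. Together with $W\to W_0$, this is an equivariant retraction $\Omega(E)^\times\to\Omega^\times$.
\end{proof}

\begin{lemma}\label{lem_two}
If $a,b$ is a basis of $E[2]$, then $\ob(E_{s,a}\times E_{t,b})\ne0$.
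\end{lemma}
\begin{proof}
Translation gives a faithful action of $E[2]$ on $E/\{\pm1\}=\PP^1_\CC$. This action has no fixed point, because a finite group of automorphisms of $\PP^1_\CC$ that fixes a point is cyclic. Let $C$ be the conic over $k'$ obtained by twisting $\PP^1$ by the sum $\Gamma_{k'}\to E[2]$ of the two defining homomorphisms. This sum is surjective. A $k'$-point of $C$ would therefore reduce, under the valuation of $\Omega$, to a fixed point of $E[2]$ in $\PP^1(\CC)$. So $C(k')=\emptyset$, and $\Br k'\to\Br C$ is not injective. Thus $\ob(C)\ne0$. Addition on $E$ induces a morphism $E_{s,a}\times E_{t,b}\to C$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_counter}]
Part (i) follows from the two lemmas. For (ii), let $c$ denote complex conjugation, which generates $\Gal(k'/k)$. Choose $E$ such that $j(E)$ and its conjugate are algebraically independent over $\QQ$. Then $E$ and ${}^cE$ are not isogenous. Take a basis $a,b$ of $E[2]$, and put
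\[
X_1=E_{s,a},\qquad X_2=({}^cE)_{t,c(b)},\qquad X'=X_1\times X_2.
\]
Since $\Pic\ol{X'}=\Pic\ol X_1\oplus\Pic\ol X_2$, the projections induce an isomorphism $\cN(X_1)\oplus\cN(X_2)\to\cN(X')$. It pulls $e(X')$ back to $(e(X_1),e(X_2))$, which is zero by Lemma \ref{lem_one}. So $\ob(X')=0$, as also follows from \cite{Wo}.

On the other hand, $(R_{k'/k}X')_{k'}=X'\times{}^cX'$ projects onto $X_1\times{}^cX_2=E_{s,a}\times E_{t,b}$. By Lemma \ref{lem_two} its elementary obstruction is non-zero. Hence $\ob(R_{k'/k}X')\ne0$.
\end{proof}

\section{Retractions on open subsets}\label{sec_open}
\begin{theorem}\label{thm_open}
Let $X$ be the smooth projective curve $y^2=-x^4-1$ over $\QQ$. There is a countable field $K$ such that $\ob(X_K)\ne0$, although $\ol K^\times\to\ol K[U]^\times$ has a $\Gamma_K$-equivariant retraction for every dense open $U\subset X_K$.
\end{theorem}
\begin{proof}
For a variety $U$, let $U\to T^1_U$ be the universal morphism to a torsor under a torus. The torus has character group $\Un(\ol U)$, and the construction commutes with extension of the base field. A retraction for $U$ exists if and only if $T^1_U$ has a rational point \cite[Lem.~2.4.4]{Sk}.

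\emph{The field $K$.} We build a chain of finitely generated fields $\QQ=K_0\subset K_1\subset\cdots$, where $K_{j+1}$ is the function field of $W_j=T^1_{U_j}$ for a dense open $U_j\subset X_{K_j}$. Each $X_{K_i}$ has countably many open subsets. We can therefore arrange that, for every $i$, every dense open subset of $X_{K_i}$ becomes some $U_j$ with $j\ge i$ after base change. Then $K=\bigcup K_j$ has the required retractions. Note that $W_j$ has a point over $K_j(X)$.

\emph{A cocycle.} Suppose that $\ob(X_K)=0$. Let $E$ be the Jacobian of $X$ and $T$ its $2$-adic Tate module. The curve $X$ is a $2$-covering of $E$, given by a class $\eta_0\in H^1(\QQ,E[2])$. The group $\pi_1(X_{\ol K})$ is abelian, so Theorem \ref{thm_section} gives a section of $\pi_1(X_K)\to\Gamma_K$. Composing with $\pi_1(X_K)\to\pi_1(E_K)\to T\rtimes\Gamma_K$, we obtain a continuous cocycle $\xi\colon\Gamma_K\to T$ whose class modulo $2$ is the restriction of $\eta_0$.

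Let $i$ be minimal such that the class of $\xi$ modulo $4$ comes from some $\eta\in H^1(K_i,E[4])$. We show that $i=0$.

\emph{Descent to $\QQ$.} Assume $i\ge1$. Let $v$ be the valuation of $K_i$ attached to a prime divisor of a smooth compactification $W^c$ of $W_{i-1}$. We claim that $v$ extends to a valuation $w$ of $K(X)$ with the same value group, such that the residue field $\kappa(w)$ is a regular extension of $\kappa(v)$.

To extend $v$ to $K_i(X)$, take the product of the divisor with $X$. For $j\ge i$, the field $K_{j+1}(X)$ is the function field of a torus over $K_j(X)$. The identity component of the N\'eron model of this torus \cite[\S10.1]{BLR} is smooth with geometrically integral special fibre. The generic point of that fibre gives the next extension. Taking the union proves the claim.

The inertia group $\widehat\ZZ(1)$ of $w$ acts trivially on $T$. So the restriction of $\xi$ to it is an element of $\Hom(\widehat\ZZ(1),T)=T(-1)$ that is invariant under $\Gamma_{\kappa(w)}$. The field $\kappa(v)$ is finitely generated and $\kappa(w)/\kappa(v)$ is regular, so $\Gamma_{\kappa(w)}$ has open image in $\Gamma_\QQ$. At an odd prime $p$ of good reduction, the Frobenius eigenvalues on $T(-1)$ have absolute value $p^{-1/2}$. Hence $T(-1)$ has no non-zero invariants under an open subgroup, and $\xi$ vanishes on the inertia group of $w$. Since the ramification index of $w$ over $v$ is one, $\eta$ is unramified at $v$.

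This holds for all $v$, so $\eta\in H^1(W^c,E[4])$ by purity. The variety $W^c$ is geometrically rational, hence geometrically simply connected. Thus $\eta$ comes from $H^1(K_{i-1},E[4])$, contrary to the choice of $i$.

\emph{Conclusion.} We have $\eta\in H^1(\QQ,E[4])$. As $\QQ$ is algebraically closed in $K$, the map $H^1(\QQ,E[2])\to H^1(K,E[2])$ is injective, so $\eta$ lifts $\eta_0$. Hence $[X]$ is divisible by $2$ in $H^1(\QQ,E)$. Since $H^1(\RR,E)$ is killed by $2$, we get $X(\RR)\ne\emptyset$, which is false.
\end{proof}

\end{document}
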